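\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\F{\mathbb F}\def\A{\mathbb A}
\def\Gm{\mathbb G_m}
\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cS{\mathcal S}\def\cY{\mathcal Y}
\def\g{\mathfrak g}\def\cc{\mathfrak c}\def\bP{\mathbf P}\def\bU{\mathbf U}\def\rd{\mathrm d}
\def\Cl{\operatorname{Cl}}\def\Sel{\operatorname{Sel}}\def\Aut{\operatorname{Aut}}
\def\Gal{\operatorname{Gal}}\def\Disc{\operatorname{Disc}}\def\Hom{\operatorname{Hom}}
\def\SL{\operatorname{SL}}\def\GL{\operatorname{GL}}\def\vol{\operatorname{vol}}\def\sk{\operatorname{sk}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Davenport--Heilbronn theorems for ray class groups\\ of cyclic quartic and quaternion fields}
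\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the average size of the relative $3$-torsion in the class groups, and in the ray class groups of fixed conductor prime to $3$, of the cyclic quartic fields with a given quadratic subfield. We prove an analogous result for quaternion fields. For class groups, the values are those predicted by Cohen and Martinet. It follows that at least $92\%$ of all cyclic quartic fields have class number prime to $3$. These results are special cases of a mean value theorem for Selmer groups of quadratic twists of any irreducible two-dimensional mod $3$ Galois representation with non-cyclotomic determinant. The proof uses unipotent flows on the exceptional group $G_2$.
\end{abstract}

\section{Introduction}
By a 1971 theorem of Davenport and Heilbronn \cite{DH}, the $3$-torsion in the class group of a quadratic field has mean size $\frac43$ for real fields and $2$ for imaginary fields. Varma \cite{Va} extended this to ray class groups of fixed conductor. Both results concern the quadratic twists of a one-dimensional Galois module over $\F_3$. Here we treat two-dimensional modules, which govern the $3$-torsion of cyclic quartic and quaternion fields.

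For a quadratic extension $K/k$, let $\Cl_3^-(K,c)$ be the group of $3$-torsion elements, in the ray class group of $K$ of conductor $c$, that are inverted by $\Gal(K/k)$.

\begin{thm}\label{C4}
Let $k$ be a quadratic field that lies in a cyclic quartic field, and let $c\ge1$ be prime to $3$. Order the cyclic quartic fields $K\supset k$ by discriminant, and put
$$\Pi(k,c)=\prod_{\substack{p\mid c\\ p\text{ splits completely in }k}}\Bigl(1+\frac{4p}{p+1}\Bigr).$$
\begin{enumerate}
\item[\rm(a)] Over real $K$, the mean of $\#\Cl_3^-(K,c)$ is $1+\frac19\Pi(k,c)$.
\item[\rm(b)] Over imaginary $K$, the mean of $\#\Cl_3^-(K,c)$ is $1+\Pi(k,c)$.
\end{enumerate}
\end{thm}

For a quaternion field, $\Cl_3^-(K,c)$ is a power of an absolutely irreducible module of order $9$, and the corresponding first moment is that of the square root of its order.

\begin{thm}\label{Q8}
Let $k$ be a biquadratic field that lies in a quaternion octic field, and let $c\ge 1$ be prime to $3$. Order the quaternion fields $K\supset k$ by discriminant. The mean of $\#\Cl_3^-(K,c)^{1/2}$ is $1+\frac19\Pi(k,c)$ over real $K$, and $1+\Pi(k,c)$ over imaginary $K$.
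\end{thm}

For $c=1$ the means $\frac{10}9$ and $2$ agree with the heuristics of Cohen and Martinet \cite{CM,WW}. Earlier proven cases of these heuristics rest on counting cubic or quartic extensions. They include Bhargava's theorem on $2$-torsion for cubic fields \cite{Bh}, and the theorem of Lemke Oliver, Wang and Wood \cite{LWW} on $3$-torsion for $2$-groups that contain a transposition. The groups $C_4$ and $Q_8$ contain none.

Bartel and Lenstra \cite{BL} showed that each $k$ in Theorem \ref{C4} accounts for a positive proportion of all cyclic quartic fields. They deduced that the heuristics fail for the part of the class group that comes from $k$. Theorem \ref{C4} concerns the remaining part, and the two results together give the following.

\begin{cor}\label{indiv}
At least $92\%$ of all cyclic quartic fields, ordered by discriminant, have class number prime to $3$. For fixed $k$, the group $\Cl_3^-(K,1)$ is trivial for at least $\frac{71}{72}$ of the real and $\frac78$ of the imaginary cyclic quartic fields, and for at least $\frac{17}{18}$ of the real and $\frac12$ of the imaginary quaternion fields.
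\end{cor}

We now state the general result. Let $M$ be an irreducible two-dimensional representation of $\Gal(\overline\Q/\Q)$ over $\F_3$, and let $M_d$ be its twist by $\Q(\sqrt d)$. Let $S$ be a finite set of primes containing $2$, $3$ and those ramified in $M$. Let $\Sigma$ be the set of squarefree integers $d$ with a given sign and a given class in $\Q_p^\times/\Q_p^{\times2}$ for each $p\in S$. Given subgroups $L_p\subset H^1(\Q_p,M_d)$ for $p\in S$, let $\Sel(M_d)\subset H^1(\Q,M_d)$ consist of the classes that are unramified outside $S$ and lie in $L_p$ for $p\in S$. Call $L_p$ \emph{isotropic} if $\cc\cup\cc=0$ in $H^2(\Q_p,\wedge^2M)$ for all $\cc\in L_p$. For example, the unramified classes are isotropic.

\begin{thm}\label{main}
Suppose that $\wedge^2M\not\cong\mu_3$. If all the $L_p$ are isotropic, or if all their annihilators $L_p^\perp$ under Tate duality are isotropic, then the mean of $\#\Sel(M_d)$ over $d\in\Sigma$, ordered by $|d|$, is $1+\tau$, where
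$$\tau=\frac1{\#H^0(\R,M_d)}\prod_{p\in S}\frac{\#L_p}{\#H^0(\Q_p,M_d)}.$$
\end{thm}

The analogous formula for kernels of $3$-isogenies is due to Bhargava, Klagsbrun, Lemke Oliver and Shnidman \cite{BKLS}. Our proof gives no error term. It is also not uniform in $M$, which is why $k$ is fixed in Theorems \ref{C4} and \ref{Q8}.

Davenport and Heilbronn count orbits in a vector space, and we know of no such space for our problem. Instead, as in $3$-descent on elliptic curves (see \cite{BS}), we attach to a Selmer element a twisted representation of the Heisenberg group of order $27$. We show that vectors in these representations correspond to pairs of points on the minimal nilpotent orbit of $G_2$, modulo a five-dimensional unipotent group $H$. (For the link between $G_2$ and binary cubic forms, see \cite{GGS}.) Letting $d$ grow amounts to translating a closed $H$-orbit, so we can count in the manner of \cite{DRS,EMS}, using theorems of Ratner and Shah. Most of the work lies in showing that no mass escapes.

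Section 2 contains the parametrization. In Section 3 we prove the upper bounds that control the cusp and the squarefree sieve. In Section 4 we prove equidistribution and deduce Theorem \ref{main}. The remaining results are derived in Section 5.

\section{Parametrization of Selmer elements}
Until \S\ref{twist} we work over $\overline\Q$. All constructions are compatible with the Galois action.

\subsection{A reflection group and its invariants}
Let $\omega$ be a primitive cube root of unity. Let $\cH\subset\SL_3$ be the group of order $27$ generated by $\mathrm{diag}(1,\omega,\omega^2)$ and the cyclic permutation, and let $\iota$ exchange the first two coordinates. Then $W=\cH\rtimes\langle\iota\rangle$ is the reflection group $G(3,3,3)$, which has nine mirrors. It acts on triples $(v,v',\delta)$, where $v=(x_i)$ is a vector, $v'=(x_i')$ is a dual vector, and $\delta\ne0$ transforms by the determinant. Put $X_i=x_i^3$ and $m_i=x_ix_i'$, with indices modulo $3$. We use the invariants
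\begin{gather*}
d=\delta^2,\qquad P=\sum X_i,\qquad Q=x_1x_2x_3,\qquad \Theta=\sum X_iX_{i+1},\qquad J=\delta^{-1}\prod_{i<l}(X_i-X_l),\\
\theta=\sum m_i,\qquad j'=\delta^{-1}\sum m_i(X_{i+1}-X_{i+2}),\qquad \Xi_0=\delta^{-1}\prod_{i<l}(m_i-m_l).
\end{gather*}
The cubic $f(x)=\prod(x-X_i)=x^3-Px^2+\Theta x-Q^3$ has discriminant $dJ^2$. Let $\sigma$ exchange $v$ and $v'$, and put $j=j'\circ\sigma$ and $J'=J\circ\sigma$.

Let $\Gamma_0\cong\SL_2(\F_3)$ be the stabilizer of $(1,-1,0)$ in the Hessian reflection group of order $648$. It normalizes $\cH$, commutes with $\iota$, and is generated by conjugates of $\mathrm{diag}(1,1,\omega)$. The group $\Gamma=\langle\Gamma_0,\sigma\rangle$, acting trivially on $\delta$, maps isomorphically onto $\Aut(\cH/\mu_3)\cong\GL_2(\F_3)$. Inspection of monomials shows that $\delta j$ spans the polynomials of bidegree $(1,4)$ that transform under $W$ by the determinant. Hence $\Gamma_0$ fixes $j$, and similarly it fixes $j'$, $J$, $J'$ and $\theta$.

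To allow $d=0$, we write $v=(q+\delta r,q-\delta r,z)$ and $v'=(q'+\delta r',q'-\delta r',z')$, and put
$$C=\{(d;q,r,z;q',r',z'):\ (q,r,z)\ne0,\ (q',r',z')\ne0\}.$$
All the invariants above are regular on $C$, and $\varpi=\rd d\wedge\rd v\wedge\rd v'/d$ is a nowhere vanishing form on $C$. On $d=0$ we have
\begin{equation}\label{j0}
j'=2q(q^3-z^3)r'-2r(2q^3+z^3)q'+6q^2rzz'.
\end{equation}
Thus $j$ and $j'$ are distinct and irreducible, both on $C$ and on $d=0$. Let $C^\circ$ be the complement of $\{j=j'=0\}$.

\subsection{The minimal nilpotent orbit of $G_2$}
The Lie algebra of $G_2$ has a grading $\g=\g_{-2}\oplus\dots\oplus\g_2$ with pieces of dimensions $1,4,4,4,1$. Let $a(t)$ act by $t^i$ on $\g_i$. The centralizer of $a$ is $\GL_2$, and its subgroup $\SL_2$ acts on $\g_{\pm1}$ as on binary cubic forms. We use coordinates $(\xi_0,\dots,\xi_3)$ in which the cubes are $(q^3,q^2z,qz^2,z^3)$. Let $\Psi$ be the cubic covariant, with $\Psi_0=\xi_0^2\xi_3-3\xi_0\xi_1\xi_2+2\xi_1^3$. Put $N=\exp(\g_1\oplus\g_2)$, and let $N^-$ be the opposite group.

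Fix $e\ne0$ in $\g_{-2}$. Its orbit $Y$ is a cone of dimension $6$, and its stabilizer is $\SL_2\ltimes N^-$. Write $y_i$ for the components of $y\in Y$, and $n(y)$ for the component of $y_0$ in the center of $\g_0$. The open set $y_2\ne0$ is isomorphic to $\Gm\times N^-$. After scaling coordinates, the point $(J,\exp(\xi+\zeta))$ has
\begin{equation}\label{cell}
y_2=J,\quad y_1=J\xi,\quad n=J\zeta,\quad y_{-1}=J\bigl(\zeta\xi-\tfrac12\Psi(\xi)\bigr),\quad y_{-2}=J(c_1\zeta^2+c_2\Disc\xi),
\end{equation}
and the rest of $y_0$ is a multiple of $J\cdot\mathrm{Hess}(\xi)$. The invariant form is $\varpi_Y=J^2\rd J\,\rd\xi\,\rd\zeta$. By the Bruhat decomposition, the divisor $y_2=0$ is irreducible. Away from the codimension $3$ locus $y_2=y_1=0$, it is smooth, and it is the union of the $N^-$-orbits of the nonzero cubes in $\g_1$. The same statements hold with the grading reversed.

The group $\Gamma_0$ acts on the mirror $\{(q,q,z)\}$. Rescaling by cube roots of unity embeds it in $\SL_2\subset G_2$ as the binary tetrahedral group.

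\begin{proposition}\label{chart}
There is a $W$-invariant, $\Gamma_0$-equivariant morphism $y:C_{j'\ne0}\to Y$ with the following properties.
\begin{enumerate}
\item[\rm(a)] Up to nonzero constants, $y_{-2}=j$, $n(y)=\theta/j'$ and $y_{-1}=\Xi/j'$, where $\Xi$ has first coordinate $\Xi_0$.
\item[\rm(b)] The map $(j',y)$ to $\Gm\times Y$ is \'etale, is birational modulo $W$, and pulls $j'^2\rd j'\wedge\varpi_Y$ back to a constant multiple of $\varpi$. Its image contains all points of codimension one.
\end{enumerate}
\end{proposition}

\begin{proof}
The weights $w_i=m_i(X_{i+1}-X_{i+2})/(\delta j')$ have sum $1$. Put
$$\varphi=\sum_iw_i\,(X_i,\ Q,\ Q^2/X_i,\ P-2X_i),\qquad n=-\theta/(2j').$$
Then $\delta j'\varphi$ is a polynomial of degree $7$ in $v$ that transforms by the determinant, so $\varphi$ is regular on $C_{j'\ne0}$. At $v=(q,q,z)$ we have $\varphi=(q^3,q^2z,qz^2,z^3)$. A form of degree $7$ is determined by its values on the nine mirrors, so $\varphi$ is $\Gamma_0$-equivariant. We have
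\begin{equation}\label{PQ}
P=2\varphi_0+\varphi_3,\qquad Q=\varphi_1,\qquad \Theta-\tfrac12(P\varphi_0+3Q\varphi_2)=-\tfrac12\sum w_if'(X_i)=Jn.
\end{equation}
Let $y^\circ$ be the point \eqref{cell} with $\xi=\varphi/J$ and $\zeta=n/J$, and write $\psi=y^\circ_{-1}$. Substituting \eqref{PQ} into $f$ gives
\begin{equation}\label{cubic}
J^{-2}f(\varphi_0+Jx)=Jx^3+(\varphi_0-\varphi_3)x^2+\Bigl(n-\frac{3(\varphi_0\varphi_3-\varphi_1\varphi_2)}{2J}\Bigr)x+\psi_0 .
\end{equation}
The coefficients are linear in $y^\circ$, and the discriminant is $d$. Also $\varphi_0-X_i=f'(X_i)(m_{i+1}-m_{i+2})/(\delta j')$. Multiplying over $i$ gives $\psi_0=\Xi_0/j'^3$. The $\Gamma_0$-translates of the coordinate $\psi_0$ span all four coordinates, so $\Xi=j'^3\psi$ is regular on $C$.

The map $y^\circ$ can have poles only along the mirrors $J=0$. There $\varphi$ is generically a nonzero cube, so all components except possibly $y^\circ_{-2}$ are regular. A pole of $y^\circ_{-2}$ would force $y^\circ_1$ to vanish, by the reversed form of \eqref{cell}. So $y^\circ$ is regular. If $y^\circ=0$ at some point, then $P=Q=\Theta=d=0$ there. Hence $q=z=0$, and $j'=0$ by \eqref{j0}. So $y^\circ$ maps $C_{j'\ne0}$ to $Y$.

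By \eqref{PQ}, the functions $j',J,P,Q,\Theta,\varphi_0,\varphi_2$ are coordinates on the part of $\Gm\times Y$ where $J\ne0$. When also $d\ne0$, they determine $(v,\delta)$ modulo $W$. They then determine $v'$, because the linear map $v'\mapsto(j',j'\varphi_0,j'\varphi_2)$ has determinant $\pm J^2/\delta$. The Jacobian of $(P,Q,\Theta)$ is a constant multiple of $\delta J$. So, up to constants,
$$j'^2\rd j'\,\varpi_Y=J^{-4}\,\rd J\,\rd P\,\rd Q\,\rd\Theta\cdot j'^2\rd j'\,\rd\varphi_0\,\rd\varphi_2=\delta^{-1}\rd\delta\,\rd v\,\rd v'=\varpi.$$
Thus $(j',y^\circ)$ is \'etale. Its image is open and contains $\{Jd\ne0\}$. It meets the irreducible divisors $\{J=0\}$ and $\{d=0,\ J\ne0\}$.

Finally, $\delta j'^4y^\circ_{-2}$ is a nonzero polynomial of bidegree $(1,4)$ that transforms by the determinant, so it is a multiple of $\delta j$. Hence $y=a(j'^{-2})y^\circ$ has all the stated properties.
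\end{proof}

\subsection{Pairs of nilpotent elements}
Scale $e$ so that $y_{-2}=je$. Where $jj'\ne0$ we can write $y=j\,ue$ with $u=\exp(\xi+\zeta)\in N$. Here $\xi$ and $\zeta$ are constant multiples of $\Xi/(jj')$ and $\theta/(jj')$.

\begin{lemma}\label{kappa}
There is an involution $\kappa$ of $N$, commuting with $a$ and inverting the center, such that $u\circ\sigma=\kappa(u)^{-1}$. It is not induced by an element of $\GL_2$.
\end{lemma}

\begin{proof}
Up to sign, $\Xi_0$ has four translates under $\Gamma_0$. As functionals on cubic forms, they are the cubes of four linear forms with cross-ratio $-\omega$. As functions on $C$, they are given by the formula for $\Xi_0$ with $m_i=\langle v',p_iv\rangle$, where the $p_i$ are the eigenprojections of one of the four subgroups of order $9$ in $\cH$.

Now $\sigma$ transposes the $p_i$. So it fixes $\Xi_0$, negates the translate belonging to the cyclic permutation, and exchanges the other two up to sign. Define $\kappa$ on $\g_1$ by $\Xi\circ\sigma=-\kappa\Xi$. It normalizes $\Gamma_0$, so it scales the invariant alternating form, which is unique up to a scalar. Distinct cubes pair nontrivially, so the multiplier is $-1$. Hence $\kappa$ extends to $N$, acting by $-1$ on the center. The formula for $u\circ\sigma$ follows because $\theta\circ\sigma=\theta$. A projective transformation that fixes two of four points and exchanges the others forces their cross-ratio to be harmonic. This proves the last assertion.
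\end{proof}

Put $G=G_2\times G_2$, $\cY=Y\times Y$ and $H=\{(h,\kappa h):h\in N\}$. We write $e$ also for $(e,e)$, and $\bP$ for its stabilizer, and we let $a(t)$ act diagonally. Let $j,j'$ denote the lowest coordinates of $(y,y')\in\cY$, and put
$$\cS=\cY_{jj'\ne0}/H\cong\Gm^2\times N,\qquad (j\,u_1e,\ j'u_2e)\mapsto(j,j',\kappa(u_2)^{-1}u_1).$$
Then $(j,j',u)$ maps $C_{jj'\ne0}$ to $\cS$. This map has the three lifts
\begin{equation}\label{lifts}
(y,\ j'e),\qquad(je,\ y\circ\sigma),\qquad(j\,u^{1/2}e,\ j'\kappa(u)^{-1/2}e),
\end{equation}
which are regular on $j'\ne0$, on $j\ne0$ and on $jj'\ne0$ respectively. Let $\gamma\in\Gamma_0$ act on $G$ and $\cY$ through $(\gamma,\sigma\gamma\sigma)$, and let $\sigma$ exchange the factors. Then $\Gamma$ preserves $H$, and the third lift is $\Gamma$-equivariant.

By Proposition \ref{chart}, $\varpi$ is the quotient of the invariant forms on $\cY$ and $H$. The functions $\Xi$ and $\theta$ extend to $\cY$. Up to nonzero constants they are
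\begin{equation}\label{bil}
\Xi=j'y_{-1}-j\kappa y'_{-1},\qquad \theta=j'n(y)+jn(y')+c_3\langle y_{-1},\kappa y'_{-1}\rangle,\qquad c_3\ne0.
\end{equation}
By \eqref{cubic}, $d$ is regular where $j'\ne0$. By symmetry and normality it is regular on $\cY$. Comparing the degrees of $j,j',\Xi,\theta$ in $(v,v',\delta)$ shows that $d$ has bidegree $(4,4)$ on $\cY$, and that $a(t)$ and the scalar $R$ act by
\begin{equation}\label{scale}
a(t):(v,v',d)\mapsto(v/t,\ v'/t,\ d/t^6),\qquad R:(v,v',d)\mapsto(Rv,\ Rv',\ R^8d).
\end{equation}

\subsection{The divisor $d=0$}
By Proposition \ref{chart}(b), the divisor of $d$ on $\cY$ is reduced.

\begin{lemma}\label{div}
{\rm(a)} Neither $\theta$ nor $d$ vanishes identically on the irreducible variety $\{j=j'=0\}\subset\cY$.

{\rm(b)} The multiplicity of $d$ along any subvariety of codimension $2$ is at most $2$.
\end{lemma}

\begin{proof}
(a) For $\theta$, use \eqref{bil}. At a general point of $\{j=j'=0\}$, the components $y_{-1}$ and $y'_{-1}$ are general cubes $\phi$ and $\phi'$. The join of two twisted cubics is all of $\mathbb P^3$. So $(\phi,\phi')\mapsto\phi-\kappa\phi'$ is dominant, and the tangent planes $T_\phi$ and $\kappa T_{\phi'}$ are complementary. The centralizer of $\phi$ in $\g_1\cong\g_{-1}$ is $T_\phi$. Hence an element of $H$, unique modulo the center, moves our point to $(\phi+[z_1,\phi],\ \phi'+[z_2,\phi'])$ with $z_i\in\g_2$. The center of $H$ translates $z_1$ and preserves $z_1+z_2$. The torus $\nu(\epsilon)=\epsilon\,a(\epsilon)$ multiplies $z_1+z_2$ by $\epsilon^2$. So $H\rtimes\nu(\Gm)$ has finite stabilizer at our point.

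Consider the variety of $(\epsilon,s,s',y,y')$ with $j=\epsilon s$, $j'=\epsilon s'$ and $ss'\ne0$. Apply $\nu(\epsilon)$ to $(y,y')$ and project to $\cS$. In the coordinates $(j,j',\Xi,\theta)$ this gives the morphism
$$\mathrm{pr}=(s,\ s',\ s'y_{-1}-s\kappa y'_{-1},\ \theta).$$
It has rank $6$ on $\epsilon=0$. For $\epsilon\ne0$ it is the quotient by $H\rtimes\Gm$, and $\nu$ preserves $\varpi$. So $\mathrm{pr}^*\varpi$ is the contraction of $\varpi_\cY\wedge\rd\epsilon/\epsilon$ along the orbits. Since $\rd j\,\rd j'\,\rd\epsilon/\epsilon=\epsilon\,\rd s\,\rd s'\,\rd\epsilon$, it vanishes to order exactly $1$ on $\epsilon=0$. Therefore $\mathrm{pr}$ maps $\epsilon=0$ onto a divisor, with ramification index $2$. Now $d$ is reduced on $\cS$, and $\mathrm{pr}^*d=\epsilon^2d(y,y')$ by \eqref{scale}. Hence $d(y,y')$ does not vanish identically on $\epsilon=0$.

(b) By (a) and symmetry, we may assume $j'\ne0$ and use the coordinates of $y^\circ$. Where $J\ne0$, the function $d$ is a unit times the discriminant of $W$. The stabilizer of a nonzero vector is $1$, $S_2$ or $S_3$, so this discriminant has multiplicity at most $2$ away from $P=Q=\Theta=0$.

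Now let $D\subset\{J=0\}$ have codimension $2$. After applying $\Gamma_0$, we may assume that $\varphi_0\ne0$ on $D$. Write $J,A,B,\psi_0$ for the coefficients in \eqref{cubic}, so that
$$d=A^2(B^2-4A\psi_0)-4JB^3+18JAB\psi_0-27J^2\psi_0^2.$$
On $J=0$, the center of $N^-$ fixes $A$ and $B$ and translates $\psi_0$. If $A$ or $B$ is nonzero on $D$, the multiplicity is therefore at most $1$. Otherwise $D$ is a component of $\{J=A=0\}$, so it is stable under that center. Then $\psi_0\ne0$ on $D$, and the multiplicity is $2$.
\end{proof}

\subsection{Lattices and frames}
From now on $y$ may also denote a point of $\cY$. We need to compare the integral structures of $C$ and $\cY$, including at primes that divide both $j$ and $j'$.

On $C$ we have the trivial rank $3$ bundles $\cL,\cL'$ with coordinates $(q,r,z)$ and $(q',r',z')$, and their nowhere vanishing sections $v,v'$. We call these the \emph{lattices}. A \emph{frame} at $x\in C^\circ$ is a coset $gH\subset G$ such that $g^{-1}e$ lies in the $H$-orbit of the lifts \eqref{lifts} of $x$. We also call $g$ itself a frame. The frames form a $\bP$-torsor on $C^\circ$.

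Let $U=U_{-1}\oplus U_0\oplus U_1$ be the $7$-dimensional representation of $G_2$. A point $y\in Y$ determines the plane $\Pi_y=yU$, and $y$ spans $\wedge^2\Pi_y$ inside $\wedge^2U\supset\g$. We have $\Pi_e=U_{-1}$. These planes form the rank $2$ bundles associated with the frames via the two factors $\SL_2$ of $\bP$.

\begin{lemma}\label{levi}
On $C^\circ$, the bundle $\Pi_y$ is isomorphic to $v^\perp\subset\cL^\vee$, and likewise for the second factor. The isomorphism is $W$-invariant. Up to scalars, it is compatible with $\Gamma$ and with \eqref{scale}.
\end{lemma}

\begin{proof}
The projection $\Pi_y\to U_{-1}$ is $N$-invariant and has determinant $j$. The quadratic covariants of $v'$ with values in $\cL$ are spanned by $B_1=(x_i'^2)$ and $B_2=(x'_{i+1}x'_{i+2})$, and $\det(v,B_1,B_2)=\delta j$. So the map $\ell\mapsto(\ell(B_1),\ell(B_2))$ on $v^\perp$ also has determinant $j$, up to a unit. It suffices to find a constant matrix that matches the two image lines along $j=0$.

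The first line is determined equivariantly by the cube $\Xi$. The second is determined by the relation $v=s_1B_1+s_2B_2$. This relation gives $m_i=s_1x_i'^3+s_2x_1'x_2'x_3'$, and so $\Xi_0=s_1^3J'$. Applying $\Gamma_0$, each of the four translates of $\Xi_0$ is $J'$ times the cube of a linear form in $(s_1,s_2)$. Hence the two lines differ by a constant projective transformation. It is unique, which gives the compatibilities.
\end{proof}

\begin{definition}
A {\bf family} is a smooth variety $T$ with a rational map to $\cS$ which, outside codimension $2$, factors \'etale locally through smooth morphisms to $C$.
\end{definition}

Two such factorizations differ by an element of $W$, which commutes with $\iota$ if $d$ vanishes somewhere. So a family has lattices and frames outside codimension $2$. We say that $T$ \emph{has lattices} if they extend to $T$ as vector bundles with nowhere vanishing sections, and that it \emph{has frames} if they extend as a $\bP$-torsor. By normality, these extensions are unique.

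For example, $C$ has lattices, and $\cY$ is a family with frames $\{g:gy=e\}$. Once $C$ is known to have frames, we let $T_C\to C$ be the associated bundle with fiber $\cY$. Once $\cY$ is known to have lattices, we let $T_\cY\to\cY$ be the bundle of pairs of nonzero vectors in $\cL$ and $\cL'$. Both are families, mapping to $\cS$ through the fiber variable, and both have a tautological section.

\begin{proposition}\label{ext}
\begin{enumerate}
\item[\rm(a)] The family $\cY$ has lattices. The families $C$ and $T_\cY$ have frames.
\item[\rm(b)] The map to $\cS$ lifts \'etale locally to $C$ on the complement $\cY^{\rm reg}$ of the singular locus of $d=0$. It also does so near the tautological section of $T_C$.
\item[\rm(c)] The map to $\cS$ lifts locally to $\cY$ near the tautological section of $T_\cY$.
\end{enumerate}
By uniqueness, these lifts respect lattices and frames.
\end{proposition}

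\begin{proof}
We use the following fact: a torsor under a vector bundle on a smooth variety extends across any subset of codimension at least $3$, since the local cohomology $H^2$ vanishes.

\emph{Lattices on $\cY$.} At points of codimension $2$, the bundles extend by taking reflexive hulls. The sections $v,v'$ extend, and so do $j,j',\theta$ as forms on the bundles. These forms have positive degree in both $v$ and $v'$, and by Lemma \ref{div}(a) they have no common zero in codimension $2$. So $v,v'\ne0$ there. Outside codimension $3$, $\cL$ is now an extension of $\Pi_y^\vee$ by the trivial bundle, by Lemma \ref{levi}. This extension extends to $\cY$, and the same holds for $\cL'$.

\emph{Lifting to $C$.} Let $T$ be a family on which $d=0$ is smooth. Then $T[\sqrt d]$ is smooth. Over it, the possible pairs $(v,v')$ form a generic $\cH$-torsor that is unramified in codimension $1$. By purity of the branch locus this torsor is \'etale, and $v,v'$ are regular on it. Split it locally. Near a zero of $d$, the involution $\sqrt d\mapsto-\sqrt d$ acts on $(v,v')$ by a reflection, which we may conjugate to $\iota$. Then $q,r,z,q',r',z'$ are regular functions on an \'etale neighborhood in $T$. For $T=\cY^{\rm reg}$ both triples are nonzero, because $\cY$ has lattices. This proves the first part of (b).

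\emph{Frames on $C$.} At a point of codimension $2$ outside $C^\circ$, the induced $G$-torsor extends, because $G$ is reductive and the local ring is regular of dimension $2$ \cite[Th\'eor\`eme 6.13]{CTS}. The section $(y,y')$ extends to the closed cone bundle, and so does the form $d$ of bidegree $(4,4)$. By \eqref{j0}, $d\ne0$ at our point, so $y,y'\ne0$. Thus the $\bP$-torsor extends outside codimension $3$. Its reductive quotient extends everywhere by Lemma \ref{levi}. The unipotent radical of $\bP$ is filtered by vector groups, so the torsor extends to $C$.

The lifting argument now applies to $T_C$ near its tautological section. The two triples are nonzero on that section, hence near it. This completes (b).

\emph{Frames on $T_\cY$.} Over $\cY^{\rm reg}$, the family $T_\cY$ maps locally to $C$, so it has frames. Any other point of codimension $2$ is the generic point of the fiber over a codimension $2$ point of $\cY$ with $d=0$. By Lemma \ref{div}(a), $j$ or $j'$ is nonzero there. The corresponding lift in \eqref{lifts} is regular by normality. Both of its components are nonzero on the tautological section, hence at the generic point of the fiber. We then cross codimension $3$ as before.

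\emph{Lifting to $\cY$.} On the tautological section of $T_\cY$, the frames restrict to those of $\cY$. So nearby we can choose a local section of the cone bundle on which $jj'$ is invertible. Its image in $\cS$ has a regular lift to $\cY$. Matching the section with this lift trivializes the $H$-torsor of lifts outside codimension $2$. Hence it trivializes the $G$-torsor everywhere, and the canonical section of the cone bundle becomes the required map to $\cY$.
\end{proof}

\subsection{Twisting}\label{twist}
Let $M$ be as in Theorem \ref{main}. It is the twist of $\cH/\mu_3$ by a cocycle with values in $\Gamma$. We twist all the objects above by this cocycle and keep their names. Put $Z=\wedge^2M$, and let $E$ be the quadratic field cut out by $Z\otimes\mu_3$. Over $E$ the cocycle acts on each factor $G_2$ through $\SL_2$. So $G$, $\bP$ and $\cY$ are the restrictions of scalars from $E$ of the split forms of $G_2$, $\SL_2\ltimes N^-$ and $Y$. On rational points, $j$ and $j'$ are conjugate elements of $E$.

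Twisting further by $\iota$ along $\Q(\sqrt d)$ gives a central extension $1\to Z\to\cH_d\to M_d\to1$. For a field $F\supset\Q$ and $b\in H^1(F,\cH_d)$, let $V_{d,b}$ be the corresponding twist of the space of pairs $(v,v')$. It is free of rank $3$ over $E\otimes F$, and we denote its elements simply by $v$. We give it the volume form $\rd v\,\rd v'/d$, multiplied by $\sqrt{\Disc E}$ to make it rational.

\begin{theorem}\label{param}
For $d\in F^\times$, the following sets are in natural bijection: the points of $\cS(F)$ with invariant $d$; the $H(F)$-orbits in $\cY(F)$ with invariant $d$ and $jj'\ne0$; and the isomorphism classes of pairs $(b,v)$ with $v\in V_{d,b}$ and $jj'\ne0$. These pairs have no automorphisms.
\end{theorem}

\begin{proof}
The group $H$ is unipotent, so $H^1(F,H)$ is trivial. The group $W$ acts freely on triples with $j'\ne0$. By Propositions \ref{chart} and \ref{ext}(b), the triples with $jj'\ne0$ form a $W$-torsor over $\cS_{d\ne0}$. The result follows by Galois descent.
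\end{proof}

We may enlarge $S$, taking $L_p$ to be the unramified classes at the new primes. This splits $\Sigma$ into finitely many families and does not change $\tau$. So we assume that $\mathcal O_E[1/S]$ is principal, that all constructions of this section extend over $\Z[1/S]$, and that $S$ contains all small primes.

Let $p\notin S$. Call $x=(d,b,v)\in\cS(\Q_p)$ \emph{integral} if $p^2\nmid d$ and $x$ comes from $C(\Z_p^{\rm ur})$. Equivalently, $d\in\Z_p\setminus p^2\Z_p$, the class $b$ is unramified, and $v$ is primitive in the lattice $\cL_p\subset V_{d,b}$ given by the coordinates on $C$. This lattice has volume $1$. By Proposition \ref{ext}(a) and Lang's theorem, an integral point has \emph{integral frames}, which form a double coset $\bP(\Z_p)gH(\Q_p)$. Proposition \ref{ext}(b) gives:
\begin{equation}\label{int}
\text{if $y\in\cY(\Z_p)$, $jj'\ne0$ and $p^2\nmid d$, then its image is integral, with integral frames $\{g\in G(\Z_p):gy=e\}H(\Q_p)$.}
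\end{equation}

\begin{lemma}\label{mass}
Put $z_p=\#H^1(\Q_p,Z)/\#H^0(\Q_p,Z)$ and $z=\prod_{p\in S\cup\infty}z_p$.
\begin{enumerate}
\item[\rm(a)] If $\cc\in H^1(\Q_p,M_d)$ and $\cc\cup\cc=0$, then $\sum_{b\mapsto\cc}1/\#\Aut b=z_p/\#H^0(\Q_p,M_d)$.
\item[\rm(b)] If $\cc\in H^1(\Q,M_d)$ is unramified outside $S$ and $\cc\cup\cc=0$ at each $p\in S$, then the sum of $1/\#\Aut b$ over its lifts $b$ unramified outside $S$ equals $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements inverted by $\iota$ give an equivariant section of $\cH_d\to M_d$, whose factor set is half the commutator. So the obstruction to lifting $\cc$ is $\pm\cc\cup\cc$, and (a) follows from the cohomology sequence.

In (b), the obstruction lies in $H^2(\Q,Z)\subset\mathrm{Br}(E)$ and is locally trivial, so it vanishes. The group $H^1(\Q,Z)$ is the minus part of $E^\times/E^{\times3}$. Since $\mathcal O_E[1/S]$ is principal, some lift is unramified outside $S$. As $H^0(\Q,M_d)=0$, all such lifts form a torsor under the minus part of the $S$-units modulo cubes, and $\Aut b=H^0(\Q,Z)$. So the sum is $3^n$, where $n$ places of $S\cup\infty$ split in $E$. Local duality and the Euler characteristic formula give $z=3^n$.
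\end{proof}

\begin{lemma}\label{nondeg}
If $b\in H^1(\Q,\cH_d)$ has nonzero image in $H^1(\Q,M_d)$, then $j(v)\ne0$ for all nonzero $v\in V_{d,b}$.
\end{lemma}

\begin{proof}
If $j(v)=0$, then also $j'(v)=0$. The surface $j=j'=0$ in $\mathbb P^2\times\mathbb P^2$ has class $(h+4h')(4h+h')=9hh'+4(h+h')^2$. It contains the nine products of mirrors. It also contains the four $\Gamma_0$-translates of the surface $m_1=m_2=m_3$, which are indexed by the lines in $M$. So it has no other components.

Since $M$ is irreducible, our point cannot lie on exactly one of these four surfaces. Any two of them meet in six points: up to $\Gamma_0$, these are the points where the ratios $x_{i+1}/x_i$ are $1,\omega,\omega^2$ in some order and $x_i'=1/x_i$. So in every case our point has a nontrivial stabilizer in the group $W/\mu_3=M\rtimes\langle\iota\rangle$ of order $18$.

This stabilizer is stable under the Galois action twisted by $b$. It meets $M_d$ in a proper submodule, hence trivially. So it is generated by a Galois-fixed involution, which means that the image of $b$ is a coboundary.
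\end{proof}

\section{Counting points: upper bounds}
We use Tamagawa measures, and write $[H]=H(\A)/H(\Q)$. For real $t,R>0$, we let $a(t)$ and $R$ act at the real place only. Heights of vectors over $E$ are normalized so that the scalar $R$ multiplies them by $R$. For $g\in G(\A)$, let $\|g\|$ be the product of the local operator norms on $\g$. The \emph{skewness} of a normed plane over $E$ is the ratio of its two successive minima.

For $p\in S\cup\infty$, fix norms on the finitely many spaces $V_{d,b}$ over $\Q_p$, where $d$ is taken modulo squares. If $d$ is squarefree and $b$ is unramified outside $S$, these norms and the $\cL_p$ make $V_{d,b}$ a lattice of covolume $\asymp|d|$. Let $\lambda(d,b)|d|^{1/6}$ be the least height of a nonzero vector, so that $\lambda(d,b)\ll1$. For $x=(d,b,v)$, let $\sk(x)$ be the skewness of $v^\perp$.

\subsection{Nilpotent elements in a ball}
Fix a compact set $B\subset G(\A)$. For $R\ge1$, let $\Phi_R(g)$ be the number of $y\in\cY(\Q)$ such that $j(y)\ne0$, $gy\in B\cdot Re$, and $gz$ has height $\gg1$ for every nonzero $z\in\Pi_y$.

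\begin{lemma}\label{ball}
{\rm(a)} We have $\Phi_R(g)\ll R^8$ for all $g\in G(\A)$.

{\rm(b)} There is $\epsilon>0$ such that $\int_{[H]}\Phi_R(g\,a(t)h)\,\rd h\ll R^{8-\epsilon}$ whenever $t>0$ and $\|g\|\ll R^\epsilon$.
\end{lemma}

\begin{proof}
(a) Let $\bU\subset\bP$ be the maximal unipotent subgroup that fixes the first basis vector of $\Pi_e$. Let $a_s\in\GL_2(\R)$ act on $\Pi_e$ by $\mathrm{diag}(s,R/s)$. By reduction theory for $\SL_2$ over $E$, each $y$ counted is $\gamma e$ with $\gamma\in G(\Q)$ and
$$g\gamma\in B_1a_s\bU(\A).$$
Here $B_1$ is a fixed compact set, and $s\in[1,R^{1/2}]$ is a power of $2$. We bound the number of such $\gamma$ modulo $\bU(\Q)$.

Choose compact neighborhoods of the identity $B_0\subset G(\A)$ and $\bU_0\subset\bU(\A)$, with $\bU_0\bU(\Q)=\bU(\A)$. If $g\gamma\in ka_s\bU(\A)$, then every $g_1\in B_0a_s^{-1}\bU_0k^{-1}$ satisfies $g_1g\gamma\in B_0\bU(\A)$. These $g_1$ form a set of volume $\gg\prod_\alpha\max(1,\alpha(a_s)^{-1})^2$, where $\alpha$ runs over the six roots of $\bU$. For a given $g_1$, the number of cosets $\gamma$ with $g_1g\gamma\in B_0\bU(\A)$ is at most $\#(G(\Q)\cap(B_0\bU_0)^{-1}B_0\bU_0)\ll1$. All our $g_1$ lie in $B_0a_s^{-1}\bU_0B_1^{-1}$, which has volume $\ll\prod_\alpha\max(\alpha(a_s),\alpha(a_s)^{-1})^2$. So the number of $\gamma$ is $\ll\prod_\alpha\max(1,\alpha(a_s))^2$.

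The six values $\alpha(a_s)$ are $s^2/R$, $s^3/R$, $s$, $R/s$, $R^2/s^3$ and $R$. The bound is therefore $\max(R^4/s^3,R^3)^2$. Now sum over $s$.

(b) There are $O(D^6)$ $E$-lines in $\cY(\Q)$ of height at most $D$, by \cite{FMT} applied to the flag variety $Y/\Gm$, whose anticanonical bundle is $\mathcal O(3)$. Each line contributes $O(1)$ to $\Phi_R$. We may take $h$ in a fixed box in $H(\R)$.

Suppose $t\ge1$. A general $\xi\in\mathrm{Lie}\,H(\R)$ of degree $1$ has nonzero discriminant in both factors. So it is the raising element of a subgroup $S_\xi$, locally isomorphic to $\SL_2$, whose diagonal torus is $a$. In a representation of $S_\xi$, a nonzero $\xi$-stable subspace cannot lie in the negative weight spaces. By compactness, $\sup_h\|a(t)hw\|\gg\|w\|$ for all $w$ in the exterior algebra of $\mathrm{Lie}\,G(\R)$. Quantitative nondivergence \cite[Theorem 5.2]{KM} now shows that the lattice $a(t)h\,\g(\mathcal O_E)$ has a nonzero vector shorter than $\eta$ only for a set of $h$ of measure $O(\eta^{c_4})$, with $c_4>0$.

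For the other $h$, reduction theory gives an element of $a(t)hG(\Q)$ of norm $\ll\eta^{-O(1)}$. Thus $\Phi_R(g\,a(t)h)\ll R^6(\|g\|/\eta)^{O(1)}$. Take $\eta$ to be a small negative power of $R$, and use (a) on the exceptional set.

Suppose $t\le1$. Conjugation by $a(t)$ then contracts $N(E\otimes\R)$. So the number of lines with $j\ne0$ and $\mathrm{ht}(a(t)hy)\le D$ is at most
$$\int\#\{y:\mathrm{ht}(a(t)uy)\ll D\}\,\rd u=t^{-12}\int\#\{y:\mathrm{ht}(uy)\ll t^2D\}\,\rd u\ll D^6.$$
Here $u$ runs over $N(E\otimes\R)/N(\mathcal O_E)$, and $y$ runs over lines with $j\ne0$. The equality follows by unfolding and conjugating $u$ by $a(t)$, since $a(t)e=t^{-2}e$. Hence $\Phi_R(g\,a(t)h)\ll R^6\|g\|^{O(1)}$ for all $h$.
\end{proof}

\subsection{The volume of the set of frames}
For $p\in S\cup\infty$, let $\cK_p$ be a compact set of local triples $(d,b,v)$, with $d\ne0$ and with both components of $v$ nonzero. We allow $jj'$ to vanish on $\cK_p$. Since $H^1(\Q_p,\bP)$ is trivial, Proposition \ref{ext}(a) lets us choose a compact set of frames covering $\cK_p$. Let $B_p\subset G(\Q_p)$ be a small compact neighborhood of the identity. Let $\Omega_p\subset G(\Q_p)$ be the product of $B_p$ with the set of chosen frames at points where $jj'\ne0$.

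For $p\notin S$, put $B_p=G(\Z_p)$, and let $\Omega_p$ be the product of $B_p$ with the set of integral frames. Let $\Omega\subset G(\A)$ be the restricted product of the $\Omega_p$. It is right invariant under $H(\A)$. Let $\eta_p(g)$ be the larger of the norms of the linear forms $j\circ g^{-1}$ and $j'\circ g^{-1}$, and put $\beta(g)=\prod_p\eta_p(g)^{-1}$.

\begin{proposition}\label{volume}
For some $\epsilon>0$ we have $\int_{\Omega/H(\A)}\beta^\epsilon<\infty$. Every $g\in\Omega$ lies in $g_0H(\A)$ for some $g_0$ with $\|g_0\|\ll\beta(g)^{O(1)}$.
\end{proposition}

\begin{proof}
Let $p\notin S$, and let $g$ be an integral frame. The points $g^{-1}\cY(\Z_p)$ form a fiber of $T_C$. A proportion $1-O(1/p)$ of them lie in the neighborhood given by Proposition \ref{ext}(b). On this fiber $d$ is an integral polynomial that takes a value not divisible by $p^2$. So a proportion $1-O(1/p)$ of them also have $p^2\nmid d$. Hence at least half of $B_pg$ consists of integral frames. It follows that, for $l\ge1$,
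$$\vol\bigl(\{g\in\Omega_p:\eta_p(g)\le p^{-l}\}/H(\Q_p)\bigr)\ll\vol\{x\text{ integral}:p^l\mid j,j'\}\ll\min(p^{-2},p^{-c_5l}),$$
with $c_5>0$.

We may moreover choose an integral frame in $B_pg$ at a point where $\max(|j|,|j'|)=\eta_p(g)$. Use one of the first two lifts in \eqref{lifts} if $p$ splits in $E$, and the third otherwise. Relative to this lift, local sections of the frame torsor on $C$ have poles of bounded order along $j'$, $j$ or $jj'$. So $gH(\Q_p)$ contains an element of norm at most $\eta_p(g)^{-O(1)}$. In particular, $\eta_p(g)=1$ implies $g\in G(\Z_p)H(\Q_p)$. Thus the local integral is at most $1+O(p^{-3/2})$ for small $\epsilon$.

Let $p\in S\cup\infty$. By Proposition \ref{ext}(b) and compactness, if $B_p$ is small, then $B_p\Omega_p$ lies (where $jj'\ne0$) in a compact set of frames over a slightly larger set $\cK_p'$. The same argument now bounds the volume of $\{\eta_p\le\eta\}$ by a positive power of $\eta$, and gives the bound on norms.
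\end{proof}

\subsection{The cusp}
Call $(d,b)$ \emph{nondegenerate} if $d\in\Sigma$, the class $b$ is unramified outside $S$, and its image in $H^1(\Q,M_d)$ is nonzero.

\begin{proposition}\label{cusp}
There is $\epsilon>0$ with the following properties.
\begin{enumerate}
\item[\rm(a)] The number of nondegenerate $(d,b)$ with $|d|\le X$ and $\lambda(d,b)\le\lambda$ is $O(\lambda^\epsilon X)$. In particular, there are $O(X)$ in total.
\item[\rm(b)] Fix the sets $\cK_p$ and a bound on $\sk(x)$. Consider the $x\in\cS(\Q)$ that are integral outside $S$, lie in $\cK_p$ for $p\in S$, and have $a(t)x\in\cK_\infty$. Only $O(\beta_0^{-\epsilon}t^6)$ of them have chosen frames with $\beta\ge\beta_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By dyadic summation, we may assume that $|d|\asymp X$ and $\lambda(d,b)\asymp R^{-1/3}$ with $R\ge1$. Choose $v$ of least height. Scale it by $E^\times$ so that it is primitive outside $S$, lies in fixed compact sets $\cK_p$ for $p\in S$, and has size $\asymp R^{-1/3}X^{1/6}$ at each infinite place. By Lemma \ref{nondeg}, $x=(d,b,v)$ lies in $\cS(\Q)$, so it has a lift $y\in\cY(\Q)$. Minkowski's second theorem gives $\sk(x)\ll\lambda(d,b)^{-3}\asymp R$.

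Define $t$ by $t^6=XR^{-8}$. By \eqref{scale}, $R^{-1}a(t)x$ lies in a fixed compact set $\cK_\infty$. The frames therefore give $g\in\Omega$ with $(\prod B_p)g\subset\Omega$ and $g\,a(t)y=Re$. By Lemma \ref{levi}, the plane $g\,a(t)\Pi_y$ has skewness $\ll R$. Its determinant has height $\asymp R$, so its nonzero vectors have height $\gg1$. Thus $y$ is counted by $\Phi_R$ throughout $(\prod B_p)g\,a(t)$.

Distinct pairs $(d,b)$ give distinct $H(\Q)$-orbits of $y$. By unfolding, the number of pairs is
$$\ll\int_{\Omega a(t)/H(\Q)}\Phi_R=t^6\int_{\Omega/H(\A)}\int_{[H]}\Phi_R(g\,a(t)h)\,\rd h\,\rd g.$$
Split the outer integral where $\beta(g)$ equals a small power of $R$. By Proposition \ref{volume}, Lemma \ref{ball}(b) applies below this point. Above it the volume is at most a negative power of $R$, and Lemma \ref{ball}(a) applies. The total is $\ll t^6R^{8-\epsilon}=XR^{-\epsilon}$ for some $\epsilon>0$.

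(b) Unfold in the same way with $R=1$, over the part of $\Omega$ where $\beta\gg\beta_0$.
\end{proof}

\subsection{Large square factors}
As in \cite{DH}, we control square factors of $d$ by passing to a smaller discriminant. For $p\notin S$, a lift $y_p\in\cY(\Z_p)$ of $x=(d,b,v)$ determines a lattice $\cL_{y_p}\subset V_{d,b}$ of volume $1$ in which $v$ is primitive, by Proposition \ref{ext}(a). This holds even if $p^2\mid d$, and we use this lattice to define the skewness.

\begin{proposition}\label{square}
Fix the sets $\cK_p$, on which $d$ satisfies the local conditions defining $\Sigma$, and fix a bound on the skewness. Let $S_1\supset S$ be finite. Count the $x\in\cS(\Q)$, each with a choice of an $H(\Z_p)$-orbit of lifts $y_p\in\cY(\Z_p)$ for every $p\notin S_1$, such that:
\begin{itemize}
\item $x\in\cK_p$ for $p\in S$, $a(t)x\in\cK_\infty$, and $x$ is integral at the primes of $S_1\setminus S$;
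\item $p^2\mid d$ for some $p\notin S_1$.
\end{itemize}
The result is $O(t^6\sum_{p\notin S_1}p^{-2})$, uniformly in $S_1$.
\end{proposition}

\begin{proof}
Fix $p\notin S$ and a local pair $(d,b)$. The frames on $T_\cY$ attach frames to all primitive $v_1\in\cL_{y_p}$. Call the lattice together with these frames the \emph{model} of $y_p$. The model and the vector $v$ determine $y_p$ modulo $H(\Z_p)$. Indeed, if $y_p$ and $hy_p$ both lie in $\cY(\Z_p)$ and have the same frames, then $h\in G(\Z_p)$.

By Proposition \ref{ext}(c), at least half of the vectors $v_1\in\cL_{y_p}$ have a lift $y_1\in\cY(\Z_p)$ with the same lattice. The lift $y_1$ even has the same model. To see this, pull $T_\cY$ back to the neighborhood in Proposition \ref{ext}(c), once along the projection and once along the lift. The results are the same family, so they have the same frames.

Let $\rho_p(m)$ be the largest number of models of a pair $(d,b)$ with $\mathrm{ord}_p\,d=m$. The number of models is unchanged when $d$ is multiplied by the square of a unit, by the action of $\nu(\Z_p^\times)$. Integrating over $v_1$ and $d$ therefore gives
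$$\rho_p(m)p^{-m}\ll\vol\{y\in\cY(\Z_p):\mathrm{ord}_p\,d=m\}.$$
Since $d$ is reduced, the set where $p^2\mid d$ has volume $O(p^{-2})$. By Lemma \ref{div}(b), the set where $p^3\mid d$ has volume $O(p^{-3})$. Hence
\begin{equation}\label{rho}
\sum_{l\ge1}\bigl(\rho_p(2l)+\rho_p(2l+1)\bigr)p^{-2l}\ll p^{-2}.
\end{equation}

Now write $d=d_0n^2$ with $d_0\in\Sigma$ and with $n>1$ prime to $S_1$. By \eqref{int}, $b$ is unramified outside $S$ and $n$. Let $\Sel_0$ be the Selmer group with all $L_p=0$. Modulo $\Sel_0(M_{d_0})$, the image of $b$ is determined by its restrictions at $S$ and at the primes dividing $n$. So there are $\ll\#\Sel_0(M_{d_0})\prod_{p\mid n}c_6$ choices for $b$, for some constant $c_6$. By Lemma \ref{mass} and Proposition \ref{cusp}(a), the sum of $\#\Sel_0(M_{d_0})$ over $|d_0|\ll t^6/n^2$ is $O(t^6/n^2)$.

Fix $b$ and the models at the primes dividing $n$. They define a lattice of covolume $\asymp|d|$. It contains a primitive vector $v$ of size $\asymp|d|^{1/6}$ with bounded skewness. So all its successive minima are $\asymp|d|^{1/6}$, and there are $O(1)$ choices for $v$. Summing over $n$ with \eqref{rho} proves the proposition.
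\end{proof}

\section{The mean size of $\Sel(M_d)$}
\subsection{Equidistribution}
\begin{proposition}\label{equi}
As $t\to\infty$, the translates $a(t)[H]$ equidistribute in $G(\A)/G(\Q)$.
\end{proposition}

\begin{proof}
By strong approximation it suffices to work in $G(\R)/\Lambda$, with $\Lambda$ a congruence subgroup. Let $S_\xi$ be as in the proof of Lemma \ref{ball}, and let $h\in H(\R)$. Shah's theorem \cite[Theorem 1.4]{Sh2} says that if $S_\xi h\Lambda$ is dense, then the curves $a(t)\exp(s\xi)h\Lambda$, $0\le s\le1$, equidistribute. The measure on the $H$-orbit is invariant under $\exp(s\xi)$. So it is enough to prove density for almost all $(\xi,h)$.

By Ratner's theorem \cite{Ra} and \cite[Proposition 3.2]{Sh1}, the orbit is dense unless $h^{-1}S_\xi h$ lies in a proper $\Q$-subgroup $G'$. Take $(\xi,h)$ with coordinates algebraically independent over $\Q$. Then $G'$ contains $S_\xi$ for every general $\xi$, and hence contains $H$ and $a$.

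The projection of $\mathrm{Lie}\,G'$ to either factor $\g$ contains $\g_1$. It is stable under $S_\xi$, so it contains $\g_{-1}$ and is all of $\g$. By Goursat's lemma, $G'$ is the graph of an automorphism of $G_2$. This automorphism fixes $a$, so it is given by an element of $\GL_2$. It induces $\kappa$ on $N$, contradicting Lemma \ref{kappa}.
\end{proof}

\subsection{The asymptotic number of integral points}
Let $F=\prod F_p$. For $p\notin S$, take $F_p$ to be the indicator function of the integral points. For $p\in S\cup\infty$, take $F_p\ge0$ continuous and supported in a set $\cK_p$ as in Proposition \ref{square}. For a continuous, compactly supported $\chi:[1,\infty)\to[0,1]$, put
$$N_\chi(t)=\sum_{x\in\cS(\Q)}F(a(t)x)\,\chi(\sk x),\qquad I(F)=\prod_{p\le\infty}\int_{\cS(\Q_p)}F_p\,|\varpi|_p.$$

\begin{proposition}\label{count}
We have $\limsup t^{-6}N_\chi(t)\le I(F)$. For every $\epsilon>0$ there is a $\chi$, independent of $F$, such that $\liminf t^{-6}N_\chi(t)\ge(1-\epsilon)I(F)$.
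\end{proposition}

\begin{proof}
Let $S_1\supset S$ be large. Let $f=\prod f_p\ge0$ be continuous and compactly supported on $\cY(\A)$, where $f_p$ is the indicator function of $\cY(\Z_p)$ for $p\notin S_1$. For these $p$, both $\int f_p$ and $\int F_p$ are $1+O(p^{-2})$. Write $f_p^H$ for the integral of $f_p$ along $H(\Q_p)$-orbits. Let $\chi_1$ be a continuous cutoff on $G(\A)/\bP(\Q)$ that bounds the skewness of $g\Pi_e$. Then
$$\Phi(g)=\sum_{\gamma\in G(\Q)/\bP(\Q)}f(g\gamma e)\chi_1(g\gamma)$$
is continuous and compactly supported on $G(\A)/G(\Q)$. The groups $G$ and $\bP$ have Tamagawa number $1$ \cite{Lai}. So Proposition \ref{equi} gives
\begin{equation}\label{lim}
\lim_{t\to\infty}\int_{[H]}\Phi(a(t)h)\,\rd h=\int_{\cY(\A)}f\,\overline\chi_1,
\end{equation}
where $\overline\chi_1$ is the mean of $\chi_1$ over $\bP(\A)/\bP(\Q)$. On the left, each $x\in\cS(\Q)$ contributes $t^{-6}f^H(a(t)x)$, weighted by $\chi_1$. The terms with $j=0$ are nonnegative.

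\emph{Upper bound.} By Proposition \ref{cusp}(b), we may discard the $x$ with $\beta>\beta_0$, for a large $\beta_0$. Take $S_1$ large in terms of $\beta_0$. By Proposition \ref{volume}, the remaining points $a(t)x$ have frames in $G(\Z_p)$ for $p\notin S_1$. At the other places they have bounded frames, and hence lifts in fixed compact sets $D_p\subset\cY(\Q_p)$.

At these places, choose $f_p$ with $f_p^H\ge F_p$ on $D_p\cap\{jj'\ne0\}$ and with $\int f_p$ close to $\int F_p$. To do so, use a section of $\cY\to\cS$ where $|jj'|\ge\eta$. Where $|jj'|\le2\eta$, add a bounded function supported near $D_p$; its integral tends to $0$ with $\eta$. By Lemma \ref{levi}, we can take $\chi_1=1$ on all terms coming from the remaining $x$. Now \eqref{lim} gives the upper bound.

\emph{Lower bound.} For $p\in S_1\cup\infty$, choose $f_p$ supported in $jj'\ne0$, with $f_p^H\le F_p$ and with $\int f_p$ close to $\int F_p$. Let $\chi_1$ be $\chi$ of the skewness of $\Pi_e$, computed with the following norms. At $S_1\cup\infty$, use the norm of $v^\perp$ at the point $ge$, transported by Lemma \ref{levi}. Elsewhere, use the norm given by $g$.

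As $g$ varies over a $\bP(\A)$-orbit, this normed plane is distributed according to Haar measure on $\SL_2(\A_E)/\SL_2(E)$. So $\overline\chi_1\ge1-\epsilon$ once $\chi=1$ on a long enough interval, whose length does not depend on $F$ or $S_1$. By \eqref{int}, the $x$ with $d$ squarefree contribute at most $t^{-6}N_\chi(t)$ to \eqref{lim}. By Proposition \ref{square}, the others contribute $O(\sum_{p\notin S_1}p^{-2})$. Let $S_1$ grow.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose first that the $L_p$ are isotropic. Let $w\ge0$ be a continuous, compactly supported function on the open half-line containing $\Sigma$, and put $X=t^6$. For $p\in S$, let $F_p$ be supported where $d$ satisfies the local condition defining $\Sigma$ and $b$ maps into $L_p$. Choose it to be locally constant, with integral $1$ over $V_{d,b}$ for each such $(d,b)$. Put
$$F_\infty(d,v)=w(d)\,\phi\bigl(v/(D|d|^{1/6})\bigr),$$
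where $D$ is large and $\phi\ge0$ is a fixed $\Aut b$-invariant bump function of integral $1$.

For $p\notin S$, the sum of $1/\#\Aut b$ over unramified $b$ is $1$. The primitive vectors have total density $\zeta_E^S(3)^{-1}$. So Lemma \ref{mass}(a) gives
\begin{equation}\label{I}
X\cdot I(F)\sim\frac{D^6}{\zeta_E^S(3)}\,\tau z\sum_{d\in\Sigma}w(d/X).
\end{equation}

On the other hand, Theorem \ref{param} expresses $N_\chi(t)$ as a sum over the $(d,b)$ for which $b$ is unramified outside $S$ and maps into $\Sel(M_d)$. Each term is $w(d/X)/\#\Aut b$ times a sum $A(d,b)$ over vectors $v$. This inner sum has three properties.
\begin{enumerate}
\item[(i)] If $A(d,b)\ne0$, then all successive minima of $V_{d,b}$ are $O_\chi(D|d|^{1/6})$. Hence $A(d,b)\ll_\chi D^6$ and $\lambda(d,b)\gg_\chi D^{-2}$.
\item[(ii)] If $b$ maps to $0$, then it comes from one of finitely many classes in $H^1(\Q,Z)$. The line through $(0,0,1)$ is then rational and has bounded height, so $\lambda(d,b)\ll|d|^{-1/6}$. By (i), $A(d,b)=0$ for large $X$.
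\item[(iii)] Suppose that $(d,b)$ is nondegenerate and $\lambda(d,b)\ge\lambda$. These lattices form a relatively compact family, and Lemma \ref{nondeg} shows that no vector is excluded by the condition $j\ne0$. So, without the factor $\chi$, the inner sum is $(1+o(1))D^6/\zeta_E^S(3)$ as $D\to\infty$, uniformly. The factor $\chi$ has no effect if it equals $1$ on an interval that is long enough in terms of $\lambda$ and $D$.
\end{enumerate}
By Proposition \ref{cusp}(a), there are $O(\lambda^\epsilon X)$ nondegenerate pairs not covered by (iii). We now apply Proposition \ref{count}. For the upper bound we choose $\lambda$, then $D$, then $\chi$. For the lower bound we choose $\chi$, then $\lambda$, then $D$, and use (i) and (ii). With \eqref{I}, we obtain
$$\sum_{(d,b)}\frac{w(d/X)}{\#\Aut b}\sim\tau z\sum_{d\in\Sigma}w(d/X),$$
where the sum is over the nondegenerate pairs that map into $\Sel(M_d)$. By Lemma \ref{mass}(b), the left side equals $z\sum_dw(d/X)(\#\Sel(M_d)-1)$. Now approximate the indicator function of $0<|d|\le1$ by $w$. Proposition \ref{cusp}(a) controls the small $|d|$, and the mean of $\#\Sel(M_d)$ is $1+\tau$.

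Suppose next that the $L_p^\perp$ are isotropic. The dual $M^*=\Hom(M,\mu_3)$ is irreducible, and $\wedge^2M^*\cong\wedge^2M$. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} gives $\#\Sel(M_d)=\tau\cdot\#\Sel(M_d^*)$, where the dual group is defined by the $L_p^\perp$. The corresponding constant for $M^*$ is $\tau^{-1}$. So the mean is $\tau(1+\tau^{-1})=1+\tau$. \hfill$\square$

\section{Proofs of Theorems \ref{C4}--\ref{Q8} and Corollary \ref{indiv}}
\subsection{Proof of Theorems \ref{C4} and \ref{Q8}}
Choose one field $K_1\supset k$ of the given type. Its Galois group, $C_4$ or $Q_8$, embeds in $\SL_2(\F_3)$. This defines an irreducible module $M$ with $\wedge^2M=\Z/3\Z$. Let $K_d$ be the field cut out by $M_d$. Every field in our family equals $K_d$ for exactly $[k:\Q]$ squarefree integers $d$. Let $S$ contain the primes dividing $c$. On each set $\Sigma$, the discriminant of $K_d$ is a constant multiple of $|d|^{[k:\Q]}$.

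Take $L_p=H^1(\Q_p,M_d)$ for $p\mid c$, and take the unramified classes for the other $p\in S$. Since $3\nmid c\,[K_d:\Q]$, inflation--restriction and class field theory give
$$\Sel(M_d)=\Hom_{\Gal(K_d/\Q)}(\Cl(K_d,c),M_d).$$
The module $\Cl_3^-(K_d,c)$ is a power $M_d^r$. The endomorphism field of $M_d$ is $\F_9$ for $C_4$ and $\F_3$ for $Q_8$. So $\#\Sel(M_d)$ is $9^r$ or $3^r$ respectively, which is the quantity to be averaged.

For $p\ne3$, the group $L_p^\perp$ consists of unramified classes. For $p=3$ we have $H^2(\Q_3,\Z/3\Z)=0$. So every $L_p^\perp$ is isotropic, and Theorem \ref{main} applies. The local Euler characteristic formula gives
$$\tau=\frac1{\#H^0(\R,M_d)}\prod_{p\mid c}\#H^0(\Q_p,M_d^*).$$
The first factor is $\frac19$ if $K_d$ is real and $1$ if it is imaginary.

If $p$ does not split completely in $k$, then the square of some element of the decomposition group acts by $-1$, so the factor at $p$ is $1$. If $p$ splits completely, then $M_d$ is locally the sum of two copies of a character $\psi$ with $\psi^2=1$. The factor at $p$ is $9$ if $\psi$ is the mod $3$ cyclotomic character, which is unramified at $p$. It is $1$ otherwise.

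In the ordering by discriminant, the local characters $\psi$ are independent, with probabilities inversely proportional to their conductors. So a given unramified character has probability $p/(2(p+1))$, also for $p=2$. The mean of the factor at $p$ is therefore $1+4p/(p+1)$. \hfill$\square$

\subsection{Proof of Corollary \ref{indiv}}
Take $c=1$. When $\Cl_3^-(K,1)$ is nontrivial, $\#\Sel(M_d)-1$ is at least $8$ for $C_4$ and at least $2$ for $Q_8$. Its mean is $\frac19$ for real fields and $1$ for imaginary fields. This gives the four proportions for fixed $k$.

Half of the cyclic quartic fields containing $k$ are real. So $\Cl_3^-(K,1)$ is trivial for at least $\frac12(\frac{71}{72}+\frac78)=\frac{67}{72}$ of them. Bartel and Lenstra \cite[\S1]{BL} show that the densities of the subfields $k$ sum to $1$, and that those of class number prime to $3$ have total density greater than $0.991$. By Fatou's lemma, the cyclic quartic fields of class number prime to $3$ have lower density at least $0.991\cdot\frac{67}{72}>0.92$. \hfill$\square$

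\end{document}
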